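\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ri}{\mathfrak{o}}
\newcommand{\mi}{\mathfrak{p}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\p}{\varpi}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title{Conductors and newforms for metaplectic and Jacobi groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

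\begin{document}

\begin{abstract}
Let $\pi$ be a genuine representation of the metaplectic group $\Mp_{2n}$ over a $p$-adic field, with $p=2$ allowed. We define newforms for $\pi$ by means of open compact subgroups of the Jacobi group. For tempered $\pi$, we prove that they exist exactly when $\pi$ is generic. They are then unique up to scalars, occur at the Artin conductor, are test vectors for the Whittaker functional, and generate all oldforms. The dimension formula extends to all standard modules. As an application, we extend the theorem of Skoruppa and Zagier on Jacobi newforms to any degree and any number field, for generic Arthur parameters.
\end{abstract}

\maketitle

\section*{Introduction}

The theory of newforms of half-integral weight is simplest when it is stated for Jacobi forms. Its model is a result of Skoruppa and Zagier. Let $f$ be a cuspidal newform of weight $2k-2$ on $\Gamma_0(N)$. Let $J_{k,m}(f)$ be the space of holomorphic Jacobi cusp forms of weight $k$ and index $m$ with the same Hecke eigenvalues as $f$ at almost all primes.

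\begin{thm}[\cite{SZ}]\label{thm:SZ}
(1) $J_{k,m}(f)$ is zero unless $N$ divides $m$ and $f$ has root number $-1$.

(2) If these conditions hold, then
\[
\dim J_{k,m}(f)=\prod_p\left(\left\lfloor\frac{\mathrm{ord}_p(m/N)}{2}\right\rfloor+1\right).
\]
In particular, $J_{k,N}(f)$ is one-dimensional.
\end{thm}

For linear groups, such statements rest on a local theory. It is due to Casselman \cite{Ca} for $\GL_2$, to Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS} and Reeder \cite{Re} for $\GL_n$, and to Roberts and Schmidt \cite{RS} for $\mathrm{PGSp}_4$. Unramified unitary groups were studied by Miyauchi \cite{Mi0,Mi}, by Atobe, Oi and Yasuda \cite{AOY}, and by Atobe \cite{At}, whose newforms lie in a Fourier--Jacobi module. Gross's conjecture for $\SO_{2n+1}$ is the subject of Tsai's thesis \cite{Ts} and of recent papers of Cheng \cite{Ch1,Ch2,Ch3}.

For metaplectic groups, the local results known to us concern rank one. Roberts and Schmidt \cite{RS2} counted the local newforms, and Ishimoto \cite{Is3} recently gave a local newform theory in odd residual characteristic. In degree two, Ishimoto \cite{Is1} proved Ibukiyama's conjectures, which correspond to index one. We know of no newform theory for $\Mp_{2n}$ with $n\geq2$, or for Jacobi forms of higher degree and arbitrary index. The aim of this paper is to give one.

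Let $F$ be a $p$-adic field, let $\W$ be a symplectic space over $F$ with basis $e_1,\dots,e_n,f_1,\dots,f_n$, and let $J=\mathrm{Sp}(\W)\ltimes H$ be the Jacobi group. Put $L_m=\sum\ri e_i+\sum\mi^mf_i$ and
\[
K_m=\mathrm{Sp}(L_m)\ltimes(L_m\times\mi^m)\subset J.
\]
If $\pi$ is a genuine representation of $\Mp_{2n}(F)$ and $\omega$ is the Weil representation, then $\pi\otimes\omega$ is a representation of $J$. We write $V(m)$ for its space of $K_m$-fixed vectors. This is the local component of a space of Jacobi forms whose index has valuation $m$.

Our plan is taken from Miyauchi's paper \cite{Mi} on $\mathrm{U}(2,1)$. He finds the conductor $2c(\mu_1)+c(\mu_2)$ of an induced representation by testing double cosets one at a time. He then obtains test vectors from the fact that a vector whose Whittaker function vanishes at the identity comes from a lower level, through an operator $\eta$. This is a form of the $\eta$-principle of \cite{RS}. We carry out both steps for $J$.

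First, we compute $V(m)$ for parabolically induced representations (Section~\ref{sec:ind}). The relevant orbits are indexed by the integers $\lceil m/2\rceil\leq i\leq m$, exactly as in \cite{Mi}.

Second, for tempered $\pi$, we determine all the vectors fixed by $\mathrm{Sp}(L_m)$ (Section~\ref{sec:temp}). We convert them into Laurent polynomials by zeta integrals, an idea of \cite{JPSS} which was adapted to orthogonal groups in \cite{Ts,Ch1}. We show that they form a free module of rank one over the spherical Hecke algebra of $\GSp_{2n}$. This replaces the classification of reducible principal series used in \cite{Mi}.

Third, we prove the $\eta$-principle in every rank (Section~\ref{sec:test}), by a version of the root exchange of Ginzburg, Rallis and Soudry \cite{GRS2}. It shows that the generator of that module is the newform.

To state the result, put
\[
b_n(d)=\binom{\lfloor d/2\rfloor+n}{n}\quad(d\geq0),\qquad b_n(d)=0\quad(d<0).
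\]

\begin{thm}\label{thm:main}
Let $F$ be any finite extension of $\mathbf{Q}_p$, and let $\pi$ be an irreducible tempered genuine representation of $\Mp_{2n}(F)$.

(1) If $\pi$ is not $\psi$-generic, then $V(m)=0$ for all $m$.

(2) If $\pi$ is $\psi$-generic and $c(\pi)$ is the Artin conductor of its $L$-parameter, then
\[
\dim V(m)=b_n(m-c(\pi))\quad\text{for all } m.
\]
In particular, the first non-zero space is $V(c(\pi))$, and it is a line.

(3) In case (2), the Whittaker functional does not vanish on $V(c(\pi))$.
\end{thm}

We also compute the zeta integral of the newform and give a basis of the oldforms (Corollary~\ref{cor:old}). The formula in (2) holds for every standard module whose tempered part is $\psi$-generic (Theorem~\ref{thm:std}). For the Langlands quotient of a reducible standard module we obtain only an upper bound.

Finally, we combine these results with the multiplicity formula of Gan and Ichino \cite{GI}. This gives Theorem~\ref{thm:global}, which extends Theorem~\ref{thm:SZ} to all degrees and all number fields for generic Arthur parameters. That theorem relies on Arthur's classification, whereas Theorem~\ref{thm:main} does not.

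\section{Preliminaries}

We fix notation in subsection~\ref{ss:not} and define newforms in subsection~\ref{ss:new}. Subsection~\ref{ss:sph} collects the facts on spherical vectors that we need.

\subsection{Notation}\label{ss:not}
Let $F$ be a finite extension of $\mathbf{Q}_p$, with ring of integers $\ri$, maximal ideal $\mi=\p\ri$ and residue field of order $q$. Fix a character $\psi$ of $F$ which is trivial on $\ri$ but not on $\mi^{-1}$. Local representations are smooth and complex. Parabolic induction and Jacquet modules are normalized. Compact induction $\ind$ and coinvariants $V_{A,\alpha}$ are not.

Let $\W=Y\oplus Y^*$, where $Y$ and $Y^*$ are isotropic with bases $e_i$ and $f_i$, and $\langle e_i,f_j\rangle=\delta_{ij}$. Put $G=\mathrm{Sp}(\W)$. We let $a\in\GL_n=\GL_n(F)$ act by $a$ on $Y$ and by ${}^ta^{-1}$ on $Y^*$. For a symmetric matrix $b$, let $\n(b)\in G$ fix $Y$ pointwise and send $f_j$ to $f_j+\sum_ib_{ij}e_i$. These elements form a group $N$, and $P=\GL_nN$ is the Siegel parabolic subgroup. We embed $\GL_r$ in the upper left corner of $\GL_n$, and write $U_r$ for its upper triangular unipotent subgroup. The stabilizer in $G$ of $Y_r=\sum_{i\leq r}Fe_i$ is denoted by $P_r$.

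The Heisenberg group is $H=\W\times F$, with
\[
(w,z)(w',z')=(w+w',z+z'+\langle w',w\rangle).
\]
We write $w$ for $(w,0)$ and put $J=G\ltimes H$. The Weil representation $\omega$ of $\Mp_{2n}(F)\ltimes H$ with central character $\psi$ acts on $C_c^\infty(Y^*)$ by
\begin{equation}\label{eq:weil}
\begin{aligned}
\omega(u')\varphi(u)&=\varphi(u+u'),&
\omega(y,z)\varphi(u)&=\psi(z+2\,{}^tuy)\varphi(u),\\
\omega(\n(b))\varphi(u)&=\psi(-{}^tubu)\varphi(u),&
\omega(\tilde a)\varphi(u)&=\chi_\psi(\tilde a)^{-1}|\det a|^{1/2}\varphi({}^tau).
\end{aligned}
\end{equation}
Here $u'\in Y^*$, $y\in Y$, $\tilde a$ is a lift of $a\in\GL_n$, and $\chi_\psi$ is a genuine character. On $\Mp_{2n}(F)$, this is the complex conjugate of the Weil representation attached to $\psi$ and the quadratic form $t^2$. We use $\chi_\psi$ to identify representations of $\GL_r$ with genuine representations of its cover. Thus $\tau\rtimes\pi^\flat$ denotes the representation induced from $\chi_\psi\tau\otimes\pi^\flat$ on the cover of $P_r$.

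For a genuine representation $\pi$ we always put $\Pi=\pi\otimes\omega$. It is a representation of $J$ with central character $\psi$. A \emph{Whittaker functional} is a linear form $\ell$ on $\Pi$ such that
\[
\ell(a\,\n(b)\,y\,v)=\psi\Big(\sum_ia_{i,i+1}+y_n\Big)\ell(v),\qquad a\in U_n,\ y\in Y.
\]
By \eqref{eq:weil}, it is the product of evaluation at $f_n/2$ and a functional on $\pi$ with character $\psi(\sum a_{i,i+1}+b_{nn}/4)$. So a non-zero $\ell$ exists if and only if $\pi$ is $\psi$-generic in the usual sense. For irreducible $\pi$ it is unique up to scalars \cite{Sz}.

Let $\pi$ be irreducible, tempered and $\psi$-generic. By Gan and Savin \cite{GS}, its theta lift with respect to $\psi$ is a tempered generic representation of the split group $\SO_{2n+1}(F)$, with the same twisted $\gamma$-factors. (The restriction $p\neq2$ in \cite{GS} is removed by \cite{GT}.) Let $\phi$ be the $L$-parameter of this lift \cite{JS}, and $c(\pi)$ the Artin conductor of $\phi$. Put $L(x)=L(\frac12+s,\phi)$, where $x=q^{-s}$. Then $L(x)^{-1}$ is a polynomial with constant term $1$ and no zero in $|x|\leq1$, and
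\begin{equation}\label{eq:gamma}
\gamma(x):=\gamma(\tfrac12+s,\phi,\psi)=\pm\,x^{c(\pi)}L(x^{-1})/L(x).
\end{equation}

Suppose that a group $A\simeq F^r$ acts smoothly on $V$. The \emph{$A$-support} of $v\in V$ is the set of characters $\alpha$ such that $v$ has non-zero image in $V_{A,\alpha}$. It is not empty if $v\neq0$, since $V$ is the space of compactly supported sections of a sheaf on the dual of $A$ with these stalks \cite{BZ1}. An operator which fixes $v$, and normalizes the action of $A$ up to scalars, permutes the $A$-support of $v$.

\subsection{Newforms}\label{ss:new}
For $m\in\mathbf{Z}$, let $L_m=\sum\ri e_i+\sum\mi^mf_i$ and let $G_m$ be its stabilizer in $G$. The groups $G_m$ are hyperspecial, and they are conjugate to each other under $\GSp(\W)$. We have $G_m\cap\GL_n=\GL_n(\ri)$, and $\n(b)\in G_m$ if and only if $b$ has entries in $\mi^{-m}$. Since $\langle L_m,L_m\rangle=\mi^m$, the set $K_m=G_m\ltimes(L_m\times\mi^m)$ is an open compact subgroup of $J$.

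\begin{defn}
We put $V(m)=\Pi^{K_m}$. The vectors in the first non-zero space $V(m)$ are called \emph{newforms for} $\pi$, and those in the later spaces \emph{oldforms}.
\end{defn}

The central character shows that $V(m)=0$ for $m<0$. Let $\eta$ be the action of $\p^{-1}1_n\in\GL_n$ on $\Pi$. It maps $\Pi^{G_m}$ bijectively onto $\Pi^{G_{m+2}}$. For integers $k$ and $m$ with $m\geq2k$, we have
\begin{equation}\label{eq:eta}
\eta^kV(m-2k)=\{v\in\Pi^{G_m}\mid v\text{ is fixed by }\p^{-k}L_m\}.
\end{equation}

\subsection{Spherical vectors}\label{ss:sph}
For $x\in(\C^\times)^r$, let $i(x)=\chi_1\times\dots\times\chi_r$ be the principal series of $\GL_r$ with $\chi_i$ unramified and $\chi_i(\p)=x_i^{-1}$. Let $S_r$ be the ring of symmetric Laurent polynomials in $x_1,\dots,x_r$. It is the center of the Iwahori block of $\GL_r$, with $f\in S_r$ acting on $i(x)$ by $f(x)$ \cite{Be}. On $\GL_r(\ri)$-fixed vectors it acts as the spherical Hecke algebra. We write $\V^\circ$ for the component of a representation $\V$ in this block.

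For $r=n$, put $I(x)=\mathrm{Ind}_P^G\,i(x)$ and
\[
\D=\{x\mid 0<|x_i|\leq1\text{ for all }i\}.
\]
For a representation $V$ of $G$, let $v\mapsto\bar v$ be the projection onto the Jacquet module $|\det|^{-(n+1)/2}\otimes V_N$.

For $d\in\mathbf{Z}$, let $R_d$ be the space of $f\in S_n$ such that
\[
f(x)=x_1^df(x_1^{-1},x_2,\dots,x_n).
\]
With $\sigma_j$ the elementary symmetric polynomials, put
\[
\Theta=\prod_i(1+x_i)\in R_1,\qquad
E_j=x_1\cdots x_n\,\sigma_j(x_1+x_1^{-1},\dots,x_n+x_n^{-1})\in R_2
\]
for $0\leq j\leq n$. If $d$ is odd, every element of $R_d$ vanishes at $x_1=-1$, so it is divisible by $\Theta$. The polynomials in $R_{2k}$ are the products of $(x_1\cdots x_n)^k$ with symmetric polynomials in the $x_i+x_i^{-1}$ of degree at most $k$ in each variable. Hence the space $R_d^+$ of polynomials in $R_d$ has the basis
\begin{equation}\label{eq:basis}
\Theta^\epsilon E_0^{k_0}\cdots E_n^{k_n},\qquad\epsilon\in\{0,1\},\quad k_j\geq0,\quad\epsilon+2\sum k_j=d.
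\end{equation}
In particular $\dim R_d^+=b_n(d)$.

The graded ring $R=\bigoplus_dx_0^dR_d$ is the ring of invariants of $A=\C[x_0^{\pm1},\dots,x_n^{\pm1}]$ under the Weyl group of $\GSp(\W)$. This group is generated by the permutations of $x_1,\dots,x_n$ and by $(x_0,x_1)\mapsto(x_0x_1,x_1^{-1})$. Since $\Theta^2=\sum_j2^{n-j}E_j$, we have
\[
R=\C[(x_0^2E_0)^{\pm1},x_0^2E_1,\dots,x_0^2E_{n-1},x_0\Theta].
\]
So $R$ is a unique factorization domain.

\begin{lem}\label{lem:sph}
Let $V$ be a representation of $G$.

(i) For $f\in R_d$, there is a Hecke operator $T_f:V^{G_m}\to V^{G_{m+d}}$ with $\overline{T_fv}=f\bar v$.

(ii) Suppose that $|x_1|\leq\dots\leq|x_n|\leq1$. An irreducible subquotient of $I(x)$ embeds in $I(x)$ if and only if it has a non-zero $G_m$-fixed vector for some $m$.

(iii) If $0\neq v\in V^{G_m}$ and $f\in S_n$ has no zero in $\D$, then $f\bar v\neq0$.
\end{lem}

\begin{proof}
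(i) Let $g_m$ be the similitude which is $1$ on $Y$ and $\p^m$ on $Y^*$, so that $G_m=g_mG_0g_m^{-1}$. The map $g\mapsto g_{m+d}^{-1}gg_m$ identifies $G_{m+d}\backslash G/G_m$ with the set of spherical double cosets of $\GSp(\W)$ whose multiplier has valuation $-d$. By the Iwasawa decomposition, such a double coset acts on $\bar v$ through its constant term along $P$. The Satake isomorphism \cite{Sa} for $\GSp(\W)$ says that these constant terms span $R_d$.

(ii) Extend $I(x)$ to an unramified principal series $I^+$ of $\GSp(\W)$. We use Kato's criterion \cite{Kat}: an unramified principal series whose character has dominant absolute value is generated by its spherical vector, provided that the stabilizer of the character in the Weyl group is generated by the reflections in the coroots on which it is trivial. The proviso always holds here, because the dual group of $\GSp(\W)$ has simply connected derived group. We apply the criterion to the contragredient of $I^+$. It follows that $I^+$ has a unique irreducible subrepresentation $\sigma^+$, and that $\sigma^+$ is spherical.

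The restriction of $\sigma^+$ to $G$ is semisimple, and it contains the line $I(x)^{G_m}$ for every $m$. This proves the ``if'' part. Conversely, the $\GSp(\W)$-translates of an irreducible subrepresentation $\sigma$ of $I(x)$ span a space which contains $\sigma^+$. So $\sigma$ has a non-zero vector fixed by a $\GSp(\W)$-conjugate of $G_0$. Such a conjugate is $G$-conjugate to some $G_m$.

(iii) Jacquet functors are exact, so we may assume that $v$ generates $V$. We may then pass to an irreducible quotient. By (ii), we are reduced to $V=I(x)$ with $x\in\D$. The natural map from the Jacquet module of $I(x)$ to $i(x)$ does not kill $\bar v$, since $G=PG_m$. Finally, $f$ acts on $i(x)$ by $f(x)\neq0$.
\end{proof}

\section{Conductors of parabolically induced representations}\label{sec:ind}

In this section we compute $V(m)$ for $\pi=\tau\rtimes\pi^\flat$. Here $\tau$ and $\pi^\flat$ are admissible representations of $\GL_r$ and $\Mp_{2n-2r}(F)$, not necessarily irreducible.

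Write $\W=Y_r\oplus\W^\flat\oplus Y_r^*$, and mark the objects attached to $\W^\flat$ and $\pi^\flat$ by $\flat$. If $\W^\flat=0$, then $V^\flat(m)=\C$ for all $m\geq0$. Let $\Gamma(k)$ be the group of matrices in $\GL_r(\ri)$ whose last row is congruent to $(0,\dots,0,1)$ modulo $\mi^k$.

\begin{prop}\label{prop:mackey}
For $m\geq0$, we have
\[
V(m)\simeq\bigoplus_{\lceil m/2\rceil\leq i\leq m}\tau^{\Gamma(m-i)}\otimes V^\flat(2i-m).
\]
\end{prop}

\begin{proof}
We realize $\omega$ in the mixed model $C_c^\infty(Y_r^*)\otimes\omega^\flat$. Then $\Pi$ is induced from a representation of $P_r\ltimes H$ on the space of compactly supported, locally constant functions
\[
\varphi:Y_r^*\to\tau\otimes\Pi^\flat.
\]
Since $G=P_rG_m$, the space $V(m)$ consists of those $\varphi$ which are fixed by $(P_r\cap G_m)\ltimes L_m$. The action is as follows.
\begin{itemize}
\item $J^\flat$ acts on the values of $\varphi$, and $a\in\GL_r(\ri)$ sends $\varphi$ to $\tau(a)\varphi({}^ta\,\cdot)$.
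\item $Y_r^*$ acts by translations, and $y\in Y_r$ by the function $\psi(2\,{}^tuy)$.
\item Let $g$ lie in the unipotent radical of $P_r$. Write $g^{-1}u=u+c_g(u)+b_g(u)$ with $c_g(u)\in\W^\flat$ and $b_g(u)\in Y_r$. Then
\[
(g\varphi)(u)=\psi(\langle b_g(u),u\rangle)\,\Pi^\flat(c_g(u))\varphi(u).
\]
\end{itemize}

Invariance under the diagonal $\n(b)$ in $G_m$ forces $u_j^2\in\mi^m$ for every coordinate $u_j$ of a point in the support of $\varphi$. Also, $\varphi$ is invariant under translation by $(\mi^m)^r$. So $\varphi$ is a function on $(\mi^{\lceil m/2\rceil}/\mi^m)^r$, and the condition imposed by $Y_r\cap L_m$ holds automatically. The $\GL_r(\ri)$-orbits on this set are represented by $\p^if_r$ with $\lceil m/2\rceil\leq i\leq m$. The stabilizer of $\p^if_r$ is $\Gamma(m-i)$.

Let $u$ lie in the orbit of $\p^if_r$, and let $g\in G_m$ lie in the unipotent radical. Then $\langle b_g(u),u\rangle\in\mi^{2i-m}\subset\ri$ and $c_g(u)\in\p^{i-m}L_m^\flat$. For $u=\p^if_r$, the root subgroups show that $c_g(u)$ takes every value in this lattice.

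Therefore the invariant functions supported on this orbit correspond to the vectors in $\tau^{\Gamma(m-i)}\otimes\Pi^\flat$ which are fixed by $G_m^\flat$ and by $\p^{i-m}L_m^\flat$. By \eqref{eq:eta}, these form the space $\tau^{\Gamma(m-i)}\otimes\eta^{m-i}V^\flat(2i-m)$.
\end{proof}

\begin{thm}\label{thm:ind}
Let $\tau$ be irreducible and generic, of conductor $c(\tau)$. Suppose that there is an integer $c^\flat\geq0$ with $\dim V^\flat(m)=b_{n-r}(m-c^\flat)$ for all $m$. Then
\[
\dim V(m)=b_n(m-2c(\tau)-c^\flat)\quad\text{for all }m.
\]
\end{thm}

\begin{proof}
By \cite{JPSS} (see also \cite{Ja}) and \cite{Re}, we have
\[
\sum_k\dim\tau^{\Gamma(k)}\,t^k=t^{c(\tau)}(1-t)^{-r}.
\]
Also $\sum_db_n(d)t^d=(1+t)(1-t^2)^{-n-1}$. Proposition~\ref{prop:mackey} now gives
\[
\sum_m\dim V(m)\,t^m=\frac{t^{2c(\tau)}}{(1-t^2)^r}\cdot\frac{t^{c^\flat}(1+t)}{(1-t^2)^{n-r+1}}.\qedhere
\]
\end{proof}

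\section{Tempered case}\label{sec:temp}

In this section $\pi$ is irreducible and tempered. We determine the spaces $\Pi^{G_m}$, without regard to the action of $L_m$.

\subsection{Restriction to the mirabolic subgroup}
The group $\GL_n\ltimes Y$ is the mirabolic subgroup of $\GL_{n+1}$, and it acts on $\Pi_N$. We shall use this module and its first twisted Jacquet module. Put
\[
\V_n=|\det|^{-(n+1)/2}\otimes\Pi_N,\qquad
\V_{n-1}=|\det|^{-(n+2)/2}\otimes\Pi_{NY,\psi(y_n)}.
\]
For $r\in\{n-1,n\}$, we regard $\V_r$ as a representation of $\GL_r$. The twist is $|\det|^{-(2n-r+1)/2}$ in both cases. If $\pi$ is $\psi$-generic, we fix $\ell\neq0$ and put $W_u(a)=\ell(\V_r(a)u)$ for $u\in\V_r$ and $a\in\GL_r$.

\begin{lem}\label{lem:mira}
For $r\in\{n-1,n\}$, there are a subrepresentation $\mathcal{G}_r$ of $\V_r$ and a polynomial $Q$ with the following properties.

(i) If $\pi$ is not $\psi$-generic, then $\mathcal{G}_r=0$. Otherwise $u\mapsto W_u$ is an isomorphism $\mathcal{G}_r\simeq\ind_{U_r}^{\GL_r}\psi$.

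(ii) $Q(0)=1$, and $Q$ has no zero in $|x|\leq1$.

(iii) The element $\Delta_r=Q(x_1)\cdots Q(x_r)$ of $S_r$ maps $\V_r^\circ$ into $\mathcal{G}_r$.
\end{lem}

\begin{proof}
Let $U^{(j)}$ be the group of matrices in $U_n$ whose upper left $j\times j$ block is the identity. Let $\Pi[j]$ be the space of coinvariants of $\Pi$ under $U^{(j)}NY$. We take them with respect to $\psi(\sum_{i>j}a_{i,i+1}+y_n)$ if $j<n$, and to the trivial character if $j=n$.

The filtration of Bernstein and Zelevinsky \cite[\S3]{BZ2}, restricted to $\GL_r$, has the successive quotients
\begin{equation}\label{eq:layer}
|\det|^{-(2n-r+1)/2}\otimes\ind_{\GL_j(U^{(j)}\cap\GL_r)}^{\GL_r}\Pi[j],\qquad0\leq j\leq r.
\end{equation}
The term $j=0$ is a subrepresentation. We call it $\mathcal{G}_r$, and it satisfies (i).

Let $j\geq1$. Take the Jacquet module of $\pi$ along $P_j$, remove $\chi_\psi$, and form the Whittaker coinvariants for $\Mp_{2n-2j}(F)$. This gives a representation $\rho_j$ of $\GL_j$ of finite length. The twisted $Y$-coinvariants of $\omega$ are given by evaluation at $f_n/2$ if $j<n$, and at $0$ if $j=n$. The modulus character of $P_j$ is $|\det|^{2n-j+1}$. So \eqref{eq:weil} gives
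\[
\Pi[j]\simeq|\det|^{1/2+(2n-j+1)/2}\otimes\rho_j.
\]
The representation \eqref{eq:layer} is parabolically induced from $\GL_j\times\GL_{r-j}$, an observation also used in \cite{CS}. Since
\[
\frac12+\frac{2n-j+1}2-\frac{2n-r+1}2-\frac{r-j}2=\frac12,
\]
it is isomorphic to $(|\det|^{1/2}\rho_j)\times\ind_{U_{r-j}}^{\GL_{r-j}}\psi$.

Every irreducible subquotient of $(|\det|^{1/2}\rho_j)^\circ$ embeds in some $i(x')=\chi_1\times\dots\times\chi_j$. Then $\chi_1|\cdot|^{-1/2}$ is an exponent of the Jacquet module of $\pi$ along $P_1$. By Casselman's criterion for temperedness (see \cite{BJ} for covering groups), its value at $\p$ has modulus at most $1$. That is, $|x_1'|\geq q^{1/2}$.

Let $Q$ be a product of factors $1-x/x_1'$ over these finitely many numbers $x_1'$. The ring $S_r$ acts on the Iwahori component of \eqref{eq:layer} through $S_r\subset S_j\otimes S_{r-j}$. So $\Delta_r$ is nilpotent there for all $j\geq1$. Replacing $Q$ by a power, we get (ii) and (iii).
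\end{proof}

Lemma~\ref{lem:mira} has the following consequence when $\pi$ is $\psi$-generic:
\begin{equation}\label{eq:kill}
u\in\V_r^{\GL_r(\ri)}\ \text{ and }\ W_u=0\quad\Longrightarrow\quad\Delta_ru=0.
\end{equation}
Indeed, $\Delta_r$ acts on $u$ as a Hecke operator. So $\Delta_ru$ is an element of $\mathcal{G}_r$ with zero Whittaker function.

\begin{cor}\label{cor:nongen}
If $\pi$ is not $\psi$-generic, then $\Pi^{G_m}=0$ for all $m$.
\end{cor}

\begin{proof}
For $v\in\Pi^{G_m}$ we have $\Delta_n\bar v\in\mathcal{G}_n=0$. Apply Lemma~\ref{lem:sph} (iii).
\end{proof}

\subsection{Zeta integrals}
From now on $\pi$ is $\psi$-generic, and we write $\Delta=\Delta_n$. For $u\in\V_n^{\GL_n(\ri)}$, consider the formal series
\[
Z(u;x)=\sum_{\lambda_1\geq\dots\geq\lambda_n}W_u(\p^\lambda)\,\delta(\p^\lambda)^{-1/2}s_\lambda(x).
\]
Here $\delta$ is the modulus character of the Borel subgroup of $\GL_n$, and $s_\lambda$ is the Schur function. The function $W_u$ is determined by its values at these $\p^\lambda$. They vanish when $\lambda_n$ is sufficiently negative, because $u$ is fixed by a lattice in $Y$.

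By Shintani's formula \cite{Sh}, $Z(u;x)$ is the integral of $W_u$ against the spherical Whittaker function with Satake parameter $x$. Hence $Z(fu;x)=f(x)Z(u;x)$ for $f\in S_n$. Moreover, $Z$ maps $\mathcal{G}_n^{\GL_n(\ri)}$ bijectively onto $S_n$. So Lemma~\ref{lem:mira} shows that $\Delta Z(u)\in S_n$, and that $Z$ induces an isomorphism
\begin{equation}\label{eq:loc}
\V_n^{\GL_n(\ri)}[\Delta^{-1}]\simeq S_n[\Delta^{-1}].
\end{equation}
For $v\in\Pi^{G_m}$, we put $Z(v;x)=Z(\bar v;x)$.

\begin{lem}\label{lem:Z}
(i) $Z$ is injective on $\Pi^{G_m}$.

(ii) For every $x\in\D$, there are $m$ and $v\in\Pi^{G_m}$ with $Z(v;x)\neq0$.

(iii) For non-zero $v,v'\in\Pi^{G_m}$, the function $Z(v;x)/Z(v';x)$ is invariant under $x_1\mapsto x_1^{-1}$.
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:kill} and Lemma~\ref{lem:sph} (iii).

Let $x$ be a point with $\Delta(x)\neq0$. We make two remarks.

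First, there is a non-zero $G$-map $\Pi\to I(x)$. Indeed, the contragredient of $i(x)$ has a Whittaker functional, so there is a non-zero map $\mathcal{G}_n\to i(x)$. Compose it with $\V_n\to\V_n^\circ\xrightarrow{\Delta}\mathcal{G}_n$. The result is non-zero on $\mathcal{G}_n$, since $\Delta(x)\neq0$. Now apply Frobenius reciprocity.

Second, for any $G$-map $\Lambda:\Pi\to I(x)$ there is a constant $\kappa$ such that
\begin{equation}\label{eq:Lambda}
\Lambda(v)(1)=\kappa Z(v;x)\quad\text{for all $m$ and all }v\in\Pi^{G_m}.
\end{equation}
Indeed, $\Lambda$ comes from a map $\V_n\to i(x)$. Evaluation at the identity then gives a functional on $\V_n^{\GL_n(\ri)}$ on which $S_n$ acts through $x$. By \eqref{eq:loc}, it is a multiple of $Z(\,\cdot\,;x)$.

(ii) As $Z$ is symmetric in $x$, we may assume that $|x_1|\leq\dots\leq|x_n|$. Take $\Lambda\neq0$. By Lemma~\ref{lem:sph} (ii), its image has a non-zero $G_m$-fixed vector for some $m$. This vector is $\Lambda(v)$ for some $v\in\Pi^{G_m}$, and it does not vanish at $1$. So $Z(v;x)\neq0$ by \eqref{eq:Lambda}.

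(iii) Put $x'=(x_1^{-1},x_2,\dots,x_n)$. For $x$ in general position, $I(x)$ is irreducible and isomorphic to $I(x')$. Then a non-zero $\Lambda$ is surjective. Apply \eqref{eq:Lambda} to $\Lambda$ and to its composite with $I(x)\simeq I(x')$. We find that $Z(\,\cdot\,;x)$ and $Z(\,\cdot\,;x')$ are proportional on $\Pi^{G_m}$.
\end{proof}

We next recall the local functional equation. Put
\[
D(x)=\prod_i(1-q^{-1}x_i)\prod_{i<j}(1-q^{-1}x_ix_j).
\]

\begin{prop}[\cite{GRS1,Kap}]\label{prop:FE}
There is an integer $d_0$, independent of $\pi$, and a constant $\kappa\neq0$ such that for all $v\in\Pi^{G_0}$,
\[
\frac{Z(v;x^{-1})}{D(x^{-1})}=\kappa\,(x_1\cdots x_n)^{d_0}\prod_i\gamma(x_i)\cdot\frac{Z(v;x)}{D(x)}.
\]
\end{prop}

We explain how to read this off from the references. Let $\tau$ be the unramified generic representation of $\GL_n$ with Satake parameter $x$. The Rankin--Selberg integral for $\Mp_{2n}\times\GL_n$ is
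\[
\int_{U_nN\backslash G}\ell(gv)\,h(g)\,dg,
\]
where $h$ is a section of $\mathrm{Ind}_P^G\tau$, evaluated by a Whittaker functional of $\tau$. For the normalized spherical section $h_x$, it equals $Z(v;x)$ by the Iwasawa decomposition. By the Gindikin--Karpelevich formula, the intertwining operator normalized by Shahidi's local coefficient sends $h_x$ to $D(x)D(x^{-1})^{-1}h_{x^{-1}}$.

Kaplan \cite{Kap} proves that the factor in the resulting functional equation is the Langlands--Shahidi $\gamma$-factor of $\pi\times\tau$ at $\frac12$, times an elementary normalizing factor. By \cite{GS,JS}, the former is $\prod_i\gamma(x_i)$. The latter involves only central characters, Weil indices and powers of $|2|$, and it gives $\kappa(x_1\cdots x_n)^{d_0}$. We do not need its exact value, since $d_0$ will be determined in Section~\ref{sec:test}.

Put $c=c(\pi)+d_0$ and
\[
\Xi(v;x)=\frac{Z(v;x)}{D(x)\prod_iL(x_i)},\qquad v\in\Pi^{G_m}.
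\]
By Lemma~\ref{lem:sph} (i), we have $\Xi(T_fv)=f\,\Xi(v)$ for $f\in R_d$. Apply Proposition~\ref{prop:FE} and \eqref{eq:gamma} to $T_fv$, where $0\neq f\in R_{-m}$. Since $f(x^{-1})=(x_1\cdots x_n)^mf(x)$, we get
\begin{equation}\label{eq:FE}
\Xi(v;x^{-1})=\kappa'(x_1\cdots x_n)^{c-m}\,\Xi(v;x),\qquad v\in\Pi^{G_m},
\end{equation}
with a constant $\kappa'\neq0$.

\begin{thm}\label{thm:free}
For every $m\in\mathbf{Z}$, the map $\Xi$ is a bijection from $\Pi^{G_m}$ onto $R_{m-c}$.
\end{thm}

\begin{proof}
Injectivity is Lemma~\ref{lem:Z} (i). On $(\C^\times)^n$, the poles of $\Xi(v;x)$ lie on divisors $x_i=a$ with $|a|>1$, or $x_ix_j=q$. By \eqref{eq:FE}, they also lie on divisors $x_i=a$ with $|a|<1$, or $x_ix_j=q^{-1}$. So there are none, and $\Xi(v)\in S_n$.

Thus $M=\bigoplus_mx_0^m\,\Xi(\Pi^{G_m})$ is a graded $R$-submodule of $A$. It is finitely generated, because $A$ is finite over $R$. By Lemma~\ref{lem:Z} (iii), the ratio of two non-zero elements of $M$ of the same degree lies in the fraction field of $R$. Since $R_d\neq0$ for every $d$, the same holds for elements of different degrees.

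As $R$ is a unique factorization domain, we can therefore write $M=h\mathfrak{a}$. Here $h$ is a homogeneous element of the fraction field of $A$, and $\mathfrak{a}$ is an ideal of $R$ contained in no proper principal ideal. The zero set of $\mathfrak{a}A$ has codimension at least two. Since $h\mathfrak{a}\subset A$ and $A$ is normal, we get $h\in A$.

The function $D(x)\prod_iL(x_i)$ is finite and non-zero on $\D$. So Lemma~\ref{lem:Z} (ii) shows that $M$ has no common zero in $\C^\times\times\D$. Hence neither $h$ nor $\mathfrak{a}$ has a zero there. Every orbit of the Weyl group meets $\C^\times\times\D$, so $\mathfrak{a}=R$. Therefore $M=hR$, and $h=x_0^{m_0}f$ with $f=\Xi(v)$ for some $v\in\Pi^{G_{m_0}}$.

We know that $f$ has no zero in $\D$. By \eqref{eq:FE}, it has no zero with all $|x_i|\geq1$ either. Choose positive integers $k_i$ such that distinct monomials of $f$ have distinct degrees after the substitution $x_i=z^{k_i}$. Then $f(z^{k_1},\dots,z^{k_n})$ has no zero in $\C^\times$. So $f$ has only one monomial, and by symmetry it is a constant times a power of $E_0=x_1\cdots x_n$.

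Since $x_0^2E_0$ is a unit of $R$, we may assume that $f=1$. Then \eqref{eq:FE} gives $m_0=c$. Thus $M=x_0^cR$, which is the assertion.
\end{proof}

\section{Test vectors for the Whittaker functional}\label{sec:test}

We keep the assumption that $\pi$ is irreducible, tempered and $\psi$-generic. It remains to locate $V(m)$ inside $\Pi^{G_m}$. The following lemma is the $\eta$-principle for $J$.

\begin{lem}\label{lem:eta}
Let $m\geq2$ and $v\in V(m)$. If $\ell(av)=0$ for all $a\in\GL_{n-1}$, then $v\in\eta V(m-2)$.
\end{lem}

\begin{proof}
Put $\Lambda=\p^{-1}L_m$. Since $\langle\Lambda,\Lambda\rangle\subset\ri$, the lattice $\Lambda$ acts on $\Pi$ as an abelian group. Write
\[
v=\sum_wv_w,\qquad w\in\p^{-m}L_m/\p^{1-m}L_m,
\]
where $\Lambda$ acts on $v_w$ by $\psi(\langle\,\cdot\,,w\rangle)$. We have $gv_w=v_{gw}$ for $g\in G_m$, and $G_m$ is transitive on the non-zero classes $w$. By \eqref{eq:eta}, the component with $w=0$ lies in $\eta V(m-2)$. So it suffices to prove that $v'=v_{f_n}$ is zero.

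Suppose that $v'\neq0$. This vector is fixed by
\begin{itemize}
\item[(a)] all $g\in G_m$ with $gf_n\equiv f_n$ modulo $\p^{1-m}L_m$;
\item[(b)] all elements of $\Lambda$ whose $e_n$-coordinate lies in $\ri$.
\end{itemize}

For $a\in\GL_{n-1}$, the functional $\ell(a\,\cdot\,)$ transforms under $NY$ by $\psi(y_n)$. So it kills $v_w$ unless $w$ is represented by an element of $f_n+Y$. There are $q^n$ such classes, and $N\cap G_m$ permutes them transitively. Hence $\ell(av)=q^n\ell(av')$, and
\begin{equation}\label{eq:van}
\ell(av')=0\quad\text{for all }a\in\GL_{n-1}.
\end{equation}
We derive a contradiction in three steps.

\emph{Step 1.} Let $N_n$ be the group of those $\n(b)$ whose only non-zero entry is $b_{nn}$. Put $A_n=Fe_n\times N_n$. Denote the character $\psi(\alpha y_n+\beta b_{nn})$ of $A_n$ by $(\alpha,\beta)$. We claim that $v'$ has non-zero image in $\Pi'=\Pi_{A_n,(1,0)}$.

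The group $\mi^{-1}e_n$ acts on $v'$ by $\psi(y_n)$. By (a), $v'$ is fixed by $b_{nn}\in\mi^{1-m}$. So the $A_n$-support of $v'$ is a non-empty subset of $(1+\mi)\times\mi^{m-1}$.

By (b) and (a), $v'$ is also fixed by $uf_n$ for $u\in\mi^{m-1}$, and by $\mathrm{diag}(1,\dots,1,t)$ for $t\in1+\mi$. Conjugation by these elements acts on characters by
\[
(\alpha,\beta)\mapsto(\alpha+2u,\ \beta-\alpha u-u^2),\qquad
(\alpha,\beta)\mapsto(t\alpha,\ t^2\beta).
\]
Start from a point $(\alpha,\beta)$ of the support. Since $\alpha$ is a unit and $m\geq2$, Hensel's lemma gives $u\in\mi^{m-1}$ with $\alpha u+u^2=\beta$. So the support contains a point $(\alpha',0)$ with $\alpha'\in1+\mi$. It therefore contains $(1,0)$, as claimed.

\emph{Step 2.} Let $\W'$ be the span of the $e_i$ and $f_i$ with $i<n$. Mark the objects attached to $\W'$ by a prime. For $w\in\W'$, define $\mathbf{c}(w)\in G$ by
\[
e_n\mapsto e_n,\qquad f_n\mapsto f_n+w,\qquad w'\mapsto w'+\langle w,w'\rangle e_n\quad(w'\in\W').
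\]
We have $\mathbf{c}(w_1)\mathbf{c}(w_2)\in\mathbf{c}(w_1+w_2)N_n$. The elements $\mathbf{c}(w)$, the group $G'$ and the elements $w'\in\W'\subset H$ all commute with $A_n$, so they act on $\Pi'$. There the $\mathbf{c}(w)$ form an abelian group $C\simeq\W'$, and
\begin{equation}\label{eq:comm}
\mathbf{c}(w)\,w'=\psi(\langle w,w'\rangle)\,w'\,\mathbf{c}(w).
\end{equation}

By (a), $v'$ is fixed by $\mathbf{c}(\p^{1-m}L_m')$. By (b), it is fixed by $\p^{-1}L_m'$. These two lattices are dual to each other. So the $C$-support of $v'$ in $\Pi'$ consists of characters $\psi(\langle\,\cdot\,,w'\rangle)$ with $w'\in\p^{-1}L_m'$. By \eqref{eq:comm}, it is stable under translation by this lattice. Hence it contains the trivial character.

Thus $v'$ has a non-zero image $v''$ in the representation $\Pi''=(\Pi')_C$ of $G'$. By (a), $v''$ is fixed by $G_m'$.

\emph{Step 3.} Put $\mathcal{U}=\Pi_{N\times Fe_n,\psi(y_n)}$. The groups $Y'$ and $\mathbf{c}(Y'^*)$ act on $\mathcal{U}$ and satisfy \eqref{eq:comm}. Since $N=N'\,\mathbf{c}(Y')N_n$, we have
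\[
\mathcal{U}_{Y'}=\Pi_{NY,\psi(y_n)},\qquad\mathcal{U}_{\mathbf{c}(Y'^*)}=(\Pi'')_{N'}.
\]
Write $[\,\cdot\,]$ for the projection of $\mathcal{U}$ onto the second space, and put
\[
\mathcal{I}(u)=\int_{Y'}[yu]\,dy,\qquad u\in\mathcal{U}.
\]
Suppose that $u$ is fixed by $\mathbf{c}(\Lambda_0)$ for a lattice $\Lambda_0$ in $Y'^*$. By \eqref{eq:comm}, the integrand then vanishes outside the dual lattice of $\Lambda_0$. So the integral is a finite sum.

The map $\mathcal{I}$ factors through $\mathcal{U}_{Y'}$, and $\mathcal{I}(au)=|\det a|\,a\,\mathcal{I}(u)$ for $a\in\GL_{n-1}$. Hence it defines a $\GL_{n-1}$-map
\[
\mathcal{I}:\V_{n-1}\longrightarrow|\det|^{-n/2}\otimes(\Pi'')_{N'}.
\]
The target is the normalized Jacquet module of $\Pi''$.

For $u=v'$, take $\Lambda_0=\p^{1-m}L_m'\cap Y'^*$. Its dual lattice $\p^{-1}L_m'\cap Y'$ fixes $v'$. So $\mathcal{I}(v')$ is a positive multiple of $\overline{v''}$.

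By \eqref{eq:van} and \eqref{eq:kill}, $\Delta_{n-1}$ kills the image of $v'$ in $\V_{n-1}$. Therefore $\Delta_{n-1}\overline{v''}=0$. Since $v''\neq0$, this contradicts Lemma~\ref{lem:sph} (iii) for $G'$. (For $n=1$, the group $G'$ is trivial and $\Delta_0=1$.)
\end{proof}

\begin{prop}\label{prop:poly}
For $m\geq0$, the map $\Xi$ is a bijection from $V(m)$ onto $R_{m-c}^+$.
\end{prop}

\begin{proof}
Let $v\in\Pi^{G_m}$. The function $D(x)\prod_iL(x_i)$ is a unit of $\C[[x_1,\dots,x_n]]$. So $\Xi(v)$ is a polynomial if and only if $Z(v)$ involves no negative powers. The Schur functions form a basis of $S_n$, so this is equivalent to
\begin{equation}\label{eq:supp}
\ell(\p^\lambda v)=0\quad\text{whenever }\lambda_n<0.
\end{equation}
By Theorem~\ref{thm:free}, it suffices to show that \eqref{eq:supp} holds if and only if $v\in V(m)$.

If $v\in V(m)$, then $\ell(\p^\lambda v)=\psi(\p^{\lambda_n}y_n)\ell(\p^\lambda v)$ for all $y_n\in\ri$. This gives \eqref{eq:supp}.

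Conversely, assume \eqref{eq:supp}. Let $k\geq0$ be minimal such that $\p^kL_m$ fixes $v$, and suppose that $k\geq1$. Then $\eta^kv\in V(m+2k)$ by \eqref{eq:eta}. By \eqref{eq:supp} and the Iwasawa decomposition of $\GL_{n-1}$, we have $\ell(a\eta^kv)=0$ for all $a\in\GL_{n-1}$. Lemma~\ref{lem:eta} gives $\eta^{k-1}v\in V(m+2k-2)$. This means that $\p^{k-1}L_m$ fixes $v$, which is a contradiction. So $k=0$ and $v\in V(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Corollary~\ref{cor:nongen}. If $\pi$ is $\psi$-generic, Proposition~\ref{prop:poly} and \eqref{eq:basis} give
\[
\dim V(m)=b_n(m-c(\pi)-d_0),\qquad m\geq0.
\]

To find $d_0$, take the principal series induced from $n$ unramified unitary characters. It is a finite direct sum of irreducible tempered representations. Its $\psi$-generic summands have conductor $0$, because $\gamma$-factors are multiplicative. Let $e$ be the number of these summands. Applying Theorem~\ref{thm:ind} $n$ times, we obtain
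\[
e\,b_n(m-d_0)=b_n(m)\quad\text{for all }m\geq0.
\]
Letting $m\to\infty$ gives $e=1$. Then $\lfloor(m-d_0)/2\rfloor=\lfloor m/2\rfloor$ for all large $m$, so $d_0=0$. This proves (2).

Let $v_0\in V(c(\pi))$ be the vector with $\Xi(v_0)=1$. The constant term of $Z(v_0;x)$ is $\ell(v_0)$, so $\ell(v_0)=1$. This proves (3).
\end{proof}

The same argument describes the zeta integral of the newform and all the oldforms.

\begin{cor}\label{cor:old}
Let $v_0$ be the newform with $\ell(v_0)=1$.

(i) For the unramified generic representation $\tau$ of $\GL_n$ with Satake parameter $x$,
\[
Z(v_0;x)=D(x)\prod_iL(x_i)=\frac{L(\frac12,\pi\times\tau)}{L(1,\tau)L(1,\tau,\wedge^2)}.
\]

(ii) For $m\geq c(\pi)$, the vectors
\[
T_\Theta^{\epsilon}\,T_{E_0}^{k_0}\cdots T_{E_n}^{k_n}v_0,\qquad\epsilon\in\{0,1\},\quad k_j\geq0,\quad\epsilon+2\sum k_j=m-c(\pi),
\]
form a basis of $V(m)$. The operator $T_{E_0}$ is a constant multiple of $\eta$.
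\end{cor}

\begin{proof}
Part (i) restates $\Xi(v_0)=1$. Part (ii) follows from $\Xi(T_fv)=f\,\Xi(v)$, Theorem~\ref{thm:free}, Proposition~\ref{prop:poly} and \eqref{eq:basis}.
\end{proof}

\section{Non-tempered case and Jacobi forms}

We first pass to arbitrary irreducible representations, and then to automorphic forms.

\subsection{Standard modules}
An irreducible genuine representation $\pi$ is the Langlands quotient of a standard module
\[
\pi^{\mathrm{std}}=\tau_1\times\dots\times\tau_k\rtimes\pi^\flat,
\]
where the $\tau_i$ are essentially tempered and $\pi^\flat$ is tempered \cite{BJ}. If $\pi^\flat$ is $\psi$-generic, put $c(\pi)=2\sum_ic(\tau_i)+c(\pi^\flat)$. This is the Artin conductor of the $L$-parameter of $\pi$, since the correspondence of \cite{GS} respects Langlands data.

\begin{thm}\label{thm:std}
(i) If $\pi^\flat$ is not $\psi$-generic, then $V(m)=0$ for all $m$, both for $\pi^{\mathrm{std}}$ and for $\pi$.

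(ii) If $\pi^\flat$ is $\psi$-generic, then $\dim V(m)=b_n(m-c(\pi))$ for $\pi^{\mathrm{std}}$. For $\pi$ itself we have $\dim V(m)\leq b_n(m-c(\pi))$, with equality if $\pi^{\mathrm{std}}$ is irreducible.
\end{thm}

\begin{proof}
The $\tau_i$ are generic. So the assertions for $\pi^{\mathrm{std}}$ follow from Theorem~\ref{thm:main}, Proposition~\ref{prop:mackey} and Theorem~\ref{thm:ind}, by induction in stages. Those for $\pi$ follow because taking $K_m$-fixed vectors is exact.
\end{proof}

\subsection{Jacobi forms}
Let $k$ be a number field with ad\`ele ring $\mathbf{A}$. Now let $\psi$ be a non-trivial character of $\mathbf{A}/k$. For a finite place $v$, let $m_v$ be the largest integer such that $\psi_v$ is trivial on $\mi_v^{-m_v}$. We call $\prod_v\mi_v^{m_v}$ the \emph{index}. Put $K=\prod_{v<\infty}K_{0,v}$.

Multiplication by theta series identifies the tensor product of $\omega$ and the genuine $L^2$-spectrum of $\Mp_{2n}$ with the part of $L^2(J(k)\backslash J(\mathbf{A}))$ on which the center acts by $\psi$ (see \cite{Ik}).

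Let $\phi=\phi_1\boxplus\dots\boxplus\phi_r$ be a generic elliptic Arthur parameter. That is, the $\phi_i$ are distinct cuspidal representations of symplectic type of groups $\GL_{2n_i}(\mathbf{A})$, with $\sum n_i=n$. Let $c_v$ be the conductor exponent of $\phi_v$. The members $\pi_{\varrho_v}$ of the local $L$-packet relative to $\psi_v$ are indexed by the characters $\varrho_v$ of a component group. This group contains an element $z_i$ attached to each $\phi_i$.

We use the following results, which rest on the endoscopic classification \cite{Ar,Is2}.
\begin{itemize}
\item The $\phi$-part of the discrete spectrum of $\Mp_{2n}$ is the multiplicity-free sum of the representations $\bigotimes_v\pi_{\varrho_v}$ with $\varrho_v$ trivial for almost all $v$ and $\prod_v\varrho_v(z_i)=\varepsilon(\frac12,\phi_i)$ for all $i$ \cite{GI}.
\item For finite $v$, the standard module of $\pi_{\varrho_v}$ is irreducible \cite[\S5]{GI}. Its tempered part is $\psi_v$-generic if and only if $\varrho_v$ is trivial \cite{Ar,GS,JS}.
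\end{itemize}

Let $\mathcal{A}_\phi$ be the corresponding subspace of $L^2(J(k)\backslash J(\mathbf{A}))$. Fix $\pi_\infty=\bigotimes_{v\mid\infty}\pi_{\varrho_v}$, and put
\[
\mathcal{J}(\phi,\pi_\infty)=\Hom_{J(k_\infty)}(\pi_\infty\otimes\omega_\infty,\ \mathcal{A}_\phi^K).
\]
When $k=\mathbf{Q}$ and $\pi_\infty$ is a lowest weight representation of the appropriate sign, the images of the lowest weight vectors are classical holomorphic Jacobi forms of degree $n$ for the full Jacobi modular group.

\begin{thm}\label{thm:global}
The space $\mathcal{J}(\phi,\pi_\infty)$ is zero unless the conductor of $\phi$ divides the index and
\[
\varepsilon(\tfrac12,\phi_i)=\prod_{v\mid\infty}\varrho_v(z_i)\quad\text{for all }i.
\]
If these conditions hold, then
\[
\dim\mathcal{J}(\phi,\pi_\infty)=\prod_{v<\infty}\binom{\lfloor(m_v-c_v)/2\rfloor+n}{n}.
\]
In particular, this space is one-dimensional when the index equals the conductor.
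\end{thm}

\begin{proof}
Let $v$ be finite. The similitude $g_{m_v}$, together with $z\mapsto\p^{m_v}z$, defines an automorphism of $J(k_v)$ which carries $K_0$ to $K_{m_v}$. It carries $\psi_v$ to a character which is trivial on $\ri_v$ but not on $\mi_v^{-1}$. It also carries the Weil representation for the first character to the one for the second. By transport of structure, it preserves genericity and $L$-parameters, each taken relative to the corresponding character.

So Theorem~\ref{thm:std} applies. The space of $K_0$-fixed vectors in $\pi_{\varrho_v}\otimes\omega_v$ has dimension $b_n(m_v-c_v)$ if $\varrho_v$ is trivial, and it is zero otherwise. Hence only the representation with $\varrho_v$ trivial at all finite places can contribute to $\mathcal{J}(\phi,\pi_\infty)$. By the multiplicity formula, it occurs once if the sign condition holds, and does not occur otherwise.
\end{proof}

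For $n=1$ and $k=\mathbf{Q}$, this is the dimension formula of Theorem~\ref{thm:SZ}.

\end{document}
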